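\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\zz}{\langle z\rangle}

\begin{document}

\title[Global solutions of the 3D Prandtl equations]{On global solutions of the three-dimensional Prandtl equations near a point of attachment}
\author{Claude}
\date{Autonomous unpublished manuscript}

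\maketitle

\noindent{\bf Abstract} We consider the unsteady three-dimensional Prandtl equations near a nodal point of attachment on an analytic surface. We prove that large analytic data give a solution which exists for all time in a fixed neighborhood of this point and converges exponentially to a steady boundary layer. No monotonicity or symmetry is assumed, secondary flow and back flow are allowed, and the impulsive start is included. The data vanish on the normal through the stagnation point and satisfy a lower bound on the strain along it, and the constant in this bound is optimal. The conclusion persists under arbitrary small analytic perturbations of the data.

\section{Introduction}\label{sec.intro}

The boundary layer on a body moving through a slightly viscous fluid originates at the front stagnation point and spreads from there over the surface. It can break down in finite time at the rear of the body, whereas near the front it is expected to stay regular and to become steady. This paper proves the latter statement in three dimensions.

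Let $x\in\R^2$ be coordinates on the wall, orthonormal at the stagnation point $x=0$, and let $z>0$ be the stretched normal variable. The Prandtl equations for the tangential velocity $u(t,x,z)\in\R^2$ are
\begin{equation}\label{eq.P}
\begin{split}
&\partial_tu+u\cdot\nabla u+\Gamma(u,u)+w\partial_zu-\partial_z^2u=U\cdot\nabla U+\Gamma(U,U),\\
&w=-\int_0^z(\nabla\cdot u+\gamma\cdot u)\,dz',\qquad u|_{z=0}=0,\quad u|_{z=\infty}=U,\quad u|_{t=0}=u_0 .
\end{split}
\end{equation}
Here $\nabla=\nabla_x$ and $U(x)$ is the outer flow. The bilinear map $\Gamma(x)$ consists of the Christoffel symbols of the wall, and $\gamma(x)$ is the logarithmic gradient of its area element. Both vanish for a flat wall. We assume that $U,\Gamma,\gamma$ are real analytic near the origin, and that the origin is a nodal point of attachment:
\begin{equation}\label{e.node}
U(0)=0,\qquad A:=\nabla U(0)\ \text{ is symmetric and positive definite.}
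\end{equation}
The symmetry of $A$ is automatic for a potential outer flow. After a rotation, $A=\operatorname{diag}(a_1,a_2)$.

When the wall is flat and $U=Ax$, the system \eqref{eq.P} has the similarity solutions $u=N(t,z)x$, where the $2\times2$ matrix $N$ solves
\begin{equation}\label{eq.N}
\partial_tN-\partial_z^2N-h\partial_zN+N^2=A^2,\qquad h=\int_0^z\tr N\,dz',\qquad N|_{z=0}=0,\quad N|_{z=\infty}=A .
\end{equation}
The fields $(Nx,-h)$ also solve the Navier-Stokes equations in the half-space exactly. Howarth \cite{Ho} found the steady solution $F=\operatorname{diag}(F_1,F_2)$ given by
\begin{equation}\label{eq.F}
F_i''+HF_i'=F_i^2-a_i^2,\qquad H=\int_0^z(F_1+F_2)\,dz',\qquad F_i(0)=0,\quad F_i(\infty)=a_i .
\end{equation}
If $a_1\ne a_2$, then $F_1/F_2$ is not constant, as one sees by evaluating \eqref{eq.F} at $z=0$. The velocity thus turns across the layer. This is called secondary flow.

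In two dimensions the global theory of the Prandtl equation for large data rests on the monotonicity of $u$ in $z$. The monograph of Oleinik-Samokhin \cite{OS} treats monotone planar and axisymmetric layers, including those that start at a stagnation point. Under a favorable pressure gradient, global weak solutions are due to Xin-Zhang \cite{XZ} and global classical solutions to Jia-Lei-Yuan \cite{JLY}. The stability of steady monotone layers is proved by Guo-Wang-Zhang \cite{GWZ}. Without monotonicity, solutions can blow up \cite{EE,KVW,CGIM}, and the long time results concern small data \cite{IV,PZ}.

The three-dimensional problem is among the open questions of \cite{OS}. Liu-Wang-Yang \cite{LWY1} showed that the linearization about a shear flow with secondary flow is ill-posed in Sobolev spaces, even if the components are monotone. Local solutions exist for analytic data \cite{SC} and for Gevrey data of index at most two \cite{LMY}. Global weak solutions are obtained in \cite{LWY2} for monotone flows whose direction does not depend on $z$, which excludes secondary flow. For small data, Pan-Xu proved global existence in the axisymmetric case \cite{PX1} and long time existence without symmetry \cite{PX2}. We know of no global existence result for large data with secondary flow.

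Let $\DD_r=\{x\in\C^2:|x_1|,|x_2|<r\}$. For $v(x,z)$ holomorphic in $x$ we set
\[
\|v\|_{r,\kappa}=\sup_{x\in\DD_r,\ z>0}e^{\kappa z^2}|v(x,z)| .
\]
Initial data are continuous on $\DD_r\times[0,\infty)$, holomorphic in $x$ and real for real $x$. They need not vanish at $z=0$. A global solution is a classical solution for $t>0$, holomorphic in $x$, with the following property: for every $T$ there are $r,\kappa>0$ such that
\[
\sup_{0<t\le T}\big(\|u(t)-U\|_{r,\kappa}+\sqrt t\,\|\partial_zu(t)\|_{r,\kappa}\big)<\infty,
\]
and $u(t)\to u_0$ locally uniformly in $\DD_r\times(0,\infty)$ as $t\to0$.

\begin{theorem}[global existence and convergence]\label{theo.main}
Assume \eqref{e.node}. Let $\|u_0-U\|_{r_0,\kappa_0}<\infty$ for some $r_0,\kappa_0>0$, and suppose that
\begin{equation}\label{e.hyp}
u_0(0,z)=0,\qquad \sym\nabla u_0(0,z)+A>0\qquad\text{for all }z\ge0 .
\end{equation}
Then \eqref{eq.P} has a unique global solution. There are $r,\kappa,\lambda,C>0$ and a steady solution $u^s=F(z)x+O(|x|^2)$ such that $u$ is defined on $\DD_r$ for all time and
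\begin{equation}\label{e.conv}
\|u(t)-u^s\|_{r,\kappa}+\min(1,\sqrt t)\,\|\partial_z(u(t)-u^s)\|_{r,\kappa}\le Ce^{-\lambda t},\qquad t>0 .
\end{equation}
The germ of $u^s$ at $x=0$ does not depend on $u_0$.

Moreover, there is $\delta>0$ such that every datum $\tilde u_0$ with $\|\tilde u_0-u_0\|_{r_0,\kappa_0}\le\delta$, whether or not it satisfies \eqref{e.hyp}, gives a global solution obeying \eqref{e.conv} with the same $u^s,r,\kappa,\lambda,C$.
\end{theorem}

\begin{remark}
(1) The condition \eqref{e.hyp} involves only the line $x=0$. It puts no upper bound on the strain and no restriction on the rotation, and it allows back flow. The impulsive start $u_0=U$ always satisfies it. Thus the theorem applies, for instance, at the front stagnation point of any ellipsoid that is set impulsively into uniform translation.

\noindent(2) The matrix $A$ in \eqref{e.hyp} cannot be replaced by $\theta A$ with $\theta>1$. See Proposition \ref{prop.blow}.

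\noindent(3) Along the way we prove that Howarth's flow attracts all Navier-Stokes flows of the form \eqref{eq.N} with $\sym N|_{t=0}+A>0$ and Gaussian convergence at infinity. See Theorem \ref{theo.sim}.

\noindent(4) The result is local in $x$, and the radius $r$ depends on the data. No lateral boundary condition is imposed, since analyticity determines the solution. We make no claim about the inviscid limit.
\end{remark}

The main obstacle is that $w\partial_zu$ loses one tangential derivative. The usual remedy is to let the radius of analyticity decrease, but it then has to remain positive as $t\to\infty$. We use the outflow instead, which damps a Taylor coefficient in $x$ in proportion to its degree. Expansions of this kind were applied to plane stagnation flow by Brattkus-Davis \cite{BD} and to the Prandtl equation near an axis in \cite{CGIM}. The damping of derivatives by stretching is also the basis of the stability theory of Burgers vortices \cite{GaMa}. In our problem the damping degenerates at the wall, and the derivative loss is of the same order as the damping, so it cannot be treated as a perturbation. The key point is that the linearized equations for the Taylor coefficients are cooperative systems, and that $(F_1',F_2')$ is a positive solution of all of them. From it we build supersolutions that recover exactly one derivative, uniformly in time. The role of $F_i'$ is related to the cancellation used for monotone planar flows in \cite{AWXY,MW}.

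\subsection*{Outline of the paper}

Section \ref{sec.lin} contains the estimate for the linearization at Howarth's flow. In Section \ref{sec.nl} we first show that Howarth's flow is globally attracting for \eqref{eq.N}, and that it is stable under small analytic perturbations with no loss of radius. After a dilation in $x$, a large datum is close to a similarity flow. We follow that flow for a finite time, until the local result applies. This way of perturbing large solutions of a reduced system goes back to \cite{PRST}, and it is used for strained vortices in \cite{MMP}. The last subsection proves the optimality of \eqref{e.hyp}.

\subsection*{Notations}

We write
\[
\sigma=a_1+a_2,\qquad \zeta=\min(z,1),\qquad \zz=1+z,\qquad \cD_h=\partial_t-\partial_z^2-h\partial_z .
\]
Inequalities between symmetric matrices are meant in the sense of quadratic forms. A function holomorphic in $x$ is expanded as $v=\sum_{\beta\in\N^2}v_\beta(t,z)x^\beta$, and we always set $m=|\beta|+1$. The norm $[v]=\sum_\beta\sup_{t,z}|v_\beta|$ is submultiplicative. The nonlinear term in \eqref{eq.P} is $B(u,u)$, where $B=B_0+B_1$ and
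\[
B_0(u,v)=u\cdot\nabla v-\Big(\int_0^z\nabla\cdot u\Big)\partial_zv,\qquad
B_1(u,v)=\Gamma(u,v)-\Big(\int_0^z\gamma\cdot u\Big)\partial_zv .
\]
The linearization at a solution $N$ of \eqref{eq.N} is $\partial_t+\cL_N$, with
\[
\cL_Nv=-\partial_z^2v+B_0(Nx,v)+B_0(v,Nx).
\]
Linear parabolic equations are solved in $W^{2,1}_{p,loc}$ for all $p<\infty$. The nonlinear solutions built from them are classical for $t>0$ by the Schauder estimates.

\section{Analysis of the linearized operator}\label{sec.lin}

Let $F$ be the profile of Lemma \ref{lem.F} below. Fix $\kappa\in(0,\sigma/2)$, put $\rho=e^{-\kappa z^2}$, and define
\begin{align*}
\|v\|_{X_\lambda}&=\sum_\beta\sup_{t,z>0}\frac{e^{\lambda t}}{\rho}\Big(\frac{m+z^2}{\zeta}|v_\beta|+\sqrt{m+z^2}\,|\partial_zv_\beta|\Big),\\
\|f\|_{Y_\lambda}&=\sum_\beta\sup_{t,z>0}\frac{e^{\lambda t}\,|f_\beta|}{(\zeta^2+m^{-1})\rho}.
\end{align*}
For time-independent $v$ we write $\|v\|_X$ in place of $\|v\|_{X_0}$. The aim of this section is the following estimate.

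\begin{proposition}[linear stability]\label{prop.lin}
There are $\lambda_0,C>0$ such that, for $0\le\lambda\le\lambda_0$, $v_0\in X$ and $f\in Y_\lambda$, the problem
\[
\partial_tv+\cL_Fv=f,\qquad v|_{z=0}=0,\qquad v|_{t=0}=v_0
\]
has a unique solution in $X_\lambda$, and
\begin{equation}\label{e.lin}
\|v\|_{X_\lambda}\le C\big(\|v_0\|_X+\|f\|_{Y_\lambda}\big).
\end{equation}
The same holds, with the same constant, on every finite time interval.
\end{proposition}

The factor $m$ in $X_\lambda$ is a gain of one tangential derivative. The price is the factor $\zeta^2$ in $Y_\lambda$, which the nonlinear terms supply because of the no-slip condition.

\subsection{Two parabolic lemmas}

We use the maximum principle for bounded solutions on a half-line with $|h|\le Cz$. A discontinuity at the corner of the domain does not affect it. We also need its matrix form, in the spirit of Hamilton \cite{Ha}.

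\begin{lemma}\label{lem.max}
Let $s\ge0$ and $|h|\le C_0z$. Let $Z$ and $M$ be bounded symmetric matrices such that $\cD_hZ+MZ+ZM\ge0$ classically for $t>t_0$, $z>s$, and $Z\ge0$ at $z=s$.

\noindent{\rm(i)} If $Z(t_0)\ge0$, then $Z\ge0$.

\noindent{\rm(ii)} If $M\ge c_0\zeta I$ with $c_0>0$, then $Z(t)\ge-2e^{-\eta(t-t_0)}\sup|Z(t_0)|\,I$, where $\eta>0$ depends only on $c_0$ and $C_0$.
\end{lemma}

\begin{proof}
For large $K$ and any $\epsilon>0$, the matrix $Z+\epsilon e^{Kt}(1+z^2)I$ satisfies the inequality strictly. Testing with a null vector at a first point of degeneracy gives a contradiction, because the terms containing $M$ vanish there. This proves (i).

Let $\phi=1-\delta e^{-z}$ with $\delta\le\frac12$ small. Since $|h|e^{-z}\le C_0\zeta$, we have
\[
\cD_h\phi+2c_0\zeta\phi\ge\delta e^{-z}+(c_0-C_0\delta)\zeta\ge\eta>0 .
\]
Now (ii) follows from (i) applied to $Z+2e^{-\eta(t-t_0)}\sup|Z(t_0)|\,\phi I$.
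\end{proof}

\begin{lemma}\label{lem.grad}
Let $\cD_hv=g$ for $t,z>0$, with $v|_{z=0}=0$. Given $t_0,z_0,\ell>0$, let
\[
Q=\{(t,z):\ t,z>0,\ \ t_0-\ell^2<t\le t_0,\ \ |z-z_0|<\ell\},
\]
and assume $\ell|h|\le K$ in $Q$. If $\ell^2\le t_0$, then
\[
|\partial_zv(t_0,z_0)|\le C_K\big(\ell^{-1}\sup_Q|v|+\ell\sup_Q|g|\big).
\]
If $\ell^2>t_0$, and $v|_{t=0}$ is Lipschitz and vanishes at $z=0$, the same bound holds with $\sup_{|z-z_0|<\ell}|\partial_zv(0,z)|$ added inside the parentheses. The boundary condition is not needed when $z_0\ge\ell$.
\end{lemma}

\begin{proof}
After an odd reflection and a scaling to $\ell=1$, the first bound is the interior $W^{2,1}_p$ estimate with $p>3$; see \cite[Chapter VII]{Li}. For the second, subtract the solution of the heat equation whose datum is a Lipschitz extension of $v|_{t=0}$, and extend the difference by zero to $t<0$.
\end{proof}

\subsection{Howarth's profile}

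The existence of the profile is classical; see for instance \cite{Hs}. We give a short proof of the properties that we use.

\begin{lemma}\label{lem.F}
The problem \eqref{eq.F} has a solution with $G_i:=F_i'>0$ and $G_i'<0$. For every $\kappa_*<\sigma/2$ it satisfies $a_i-F_i+G_i+|G_i'|\le Ce^{-\kappa_*z^2}$.
\end{lemma}

\begin{proof}
Suppose that $0\le H\le\sigma z$, and that $y''+Hy'=y^2-a^2$ with $y(0)=0$ and $0\le y\le a$. By uniqueness for this equation, $y<a$. Hence $e^{\int H}y'$ is strictly decreasing. If $y'(z_0)\le0$ at some point, then $a^2-y^2\ge c>0$ beyond $z_0$, and
\[
y'(z)\le-c\int_{z_0}^ze^{-\sigma z(z-s)}\,ds\le-c'/z\qquad\text{for large }z .
\]
This contradicts $y\ge0$. So $y'>0$, and $y''<0$ by the equation. Also $y(\infty)=a$, since otherwise $e^{\int H}y'\to-\infty$.

Start from $F^{(0)}=0$ and put $H^{(n)}=\int_0^z\tr F^{(n)}$. For the above equation with $H=H^{(n)}$ and $a=a_i$, the function $F_i^{(n)}$ is a subsolution and $a_i$ is a supersolution. We take for $F_i^{(n+1)}$ a solution between them. It is increasing in $z$ and $H^{(n+1)}\ge H^{(n)}$, so the construction continues. The monotone limit solves \eqref{eq.F} and has the stated signs.

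The function $y=a_i-F_i$ solves $-y''-Hy'+(a_i+F_i)y=0$ and tends to zero. Since $H/z\to\sigma$, the function $e^{-\kappa_*z^2}$ is a supersolution for large $z$, so $y\le Ce^{-\kappa_*z^2}$. Concavity gives $G_i(z)\le y(z-1)$, and the equation bounds $G_i'$. As $\kappa_*<\sigma/2$ is arbitrary, the lemma follows.
\end{proof}

In particular $c\zeta\le F_i\le C\zeta$ and $|H-\sigma z|\le C$.

\subsection{The cooperative systems}

For $k\in\N^2\setminus\{0\}$ consider the fields
\[
v=\big(y_1\,x_1^{k_1}x_2^{k_2-1},\ y_2\,x_1^{k_1-1}x_2^{k_2}\big),\qquad y_i=y_i(t,z),
\]
where a component containing a negative power is absent. Every monomial of every component occurs for exactly one $k$, and its index $m$ equals $k_1+k_2$. We have $\nabla\cdot v=(k_1y_1+k_2y_2)x_1^{k_1-1}x_2^{k_2-1}$. Hence $\cL_F$ preserves this form and acts on $y$ by
\begin{equation}\label{e.Lk}
(\cL^ky)_i=-y_i''-Hy_i'+P_iy_i-G_i\int_0^z(k_1y_1+k_2y_2)\,dz',
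\end{equation}
where
\[
P_1=\Sigma+F_1-F_2,\qquad P_2=\Sigma+F_2-F_1,\qquad \Sigma=k_1F_1+k_2F_2 .
\]
If the component $i$ is present, then $P_i$ is a combination of $F_1$ and $F_2$ with nonnegative coefficients of sum $m$. Therefore
\begin{equation}\label{e.Pi}
cm\zeta\le P_i\le Cm\zeta,\qquad \Sigma\ge cm\zeta .
\end{equation}
Because $G_i>0$, the integral term in \eqref{e.Lk} has the sign required for a comparison principle.

\begin{lemma}\label{lem.super}
Let $\varphi=\rho/(m+z^2)$. There are $c,C>0$ independent of $k$, and functions $\bar y_1(z),\bar y_2(z)$, such that for each component that is present
\[
c\zeta\varphi\le\bar y_i\le C\zeta\varphi,\qquad (\cL^k\bar y)_i\ge c(\zeta^2+m^{-1})\rho .
\]
\end{lemma}

\begin{proof}
We keep both components in the integral in \eqref{e.Lk}. Dropping an absent one only increases $(\cL^k\bar y)_i$.

Differentiating \eqref{eq.F} gives $-G_i''-HG_i'+P_iG_i=\Sigma G_i$. Moreover $k_1G_1+k_2G_2=\Sigma'$ and $\Sigma(0)=0$. For any function $q$, an integration by parts therefore yields
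\begin{equation}\label{e.key}
\big(\cL^k(qG)\big)_i=G_i\Big(-q''-Hq'+\int_0^z\Sigma q'\,dz'\Big)-2G_i'q' .
\end{equation}
Choose $q(0)=0$ and $q'=\exp(-z-\int_0^zH)$. Then $c\zeta\le q\le\zeta$ and $-q''-Hq'=q'$. From $G_i'<0$ and \eqref{e.Pi} we get
\begin{equation}\label{e.s1}
\big(\cL^k(qG)\big)_i\ge G_i\Big(q'+\int_0^z\Sigma q'\,dz'\Big)\ge cG_i(1+m\zeta^2).
\end{equation}

It remains to correct the tail. We have $\varphi'/\varphi=-2\kappa z-e$, where $e=2z/(m+z^2)$. The quantities $e$, $ze$ and $e'$ are bounded uniformly in $m$, and $e\ge0$. Thus
\begin{equation}\label{e.phi}
-\varphi''-H\varphi'\ge\big(2\kappa(\sigma-2\kappa)z^2-C\zz\big)\varphi .
\end{equation}
By \eqref{e.Pi}, there is $z_1\ge1$ independent of $k$ such that $-\varphi''-H\varphi'+P_i\varphi\ge c\rho$ for $z\ge z_1$. Let $\psi=\eta\varphi$, where $\eta$ is a fixed smooth nondecreasing function, equal to $0$ for $z\le z_1$ and to $1$ for $z\ge z_1+1$. We have $m\int_0^\infty\psi\le C$. On $[z_1,z_1+1]$ the derivatives of $\psi$ are bounded and $G_i\ge c$. Hence
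\begin{equation}\label{e.s2}
\big(\cL^k(\psi,\psi)\big)_i\ge c\rho\,{\bf1}_{z\ge z_1+1}-CG_i\,{\bf1}_{z\ge z_1}.
\end{equation}
Set $\bar y_i=Km^{-1}qG_i+\psi$. If $K$ is large, independently of $k$, then \eqref{e.s1} absorbs the negative term in \eqref{e.s2}, and the lower bound on $\cL^k\bar y$ follows. The bounds on $\bar y_i$ hold because $G_i\ge c$ on $[0,z_1+1]$ and $(1+z^2)G_i\le C\rho$.
\end{proof}

\subsection{Proof of Proposition \ref{prop.lin}}

Fix $k$, and let $c_k$ be the contribution of the corresponding monomials to $\|v_0\|_X+\|f\|_{Y_\lambda}$. Denote the coefficients of $f$ by $f_i$. Starting from $y^{(0)}=0$, solve
\[
(\cD_H+P_i)y_i^{(n+1)}=f_i+G_i\int_0^z\big(k_1y_1^{(n)}+k_2y_2^{(n)}\big)dz'
\]
with the given initial and boundary values. Since $\bar y_i\le C\rho/m$, the lower bound of Lemma \ref{lem.super} also holds for $(\cL^k-\lambda)\bar y$ when $\lambda\le\lambda_0$, with $\lambda_0$ independent of $k$. By induction and the scalar maximum principle, $|y_i^{(n)}|\le Cc_ke^{-\lambda t}\bar y_i$ for all $n$.

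The integral term is a bounded operator on $L^\infty(0,\infty)$, because $zG_i$ is bounded. So the iteration converges on finite time intervals to the unique bounded solution, and
\[
|y_i|\le Cc_ke^{-\lambda t}\frac{\zeta\rho}{m+z^2}.
\]
Inserting this into the equation gives $|\cD_Hy_i|\le Cc_ke^{-\lambda t}\rho$. We apply Lemma \ref{lem.grad} with $\ell=(m+z^2)^{-1/2}$. On the cylinder $Q$, the product $\ell H$ is bounded and all the weights vary by bounded factors. We obtain
\[
|\partial_zy_i|\le Cc_ke^{-\lambda t}(m+z^2)^{-1/2}\rho .
\]
Summation over $k$ proves \eqref{e.lin}. The argument is unchanged on a finite time interval. \qed

\section{Nonlinear stability}\label{sec.nl}

\subsection{Global stability among similarity flows}

We begin with the local theory of \eqref{eq.N}. The difference $n=N-A$ solves
\[
\partial_tn-\partial_z^2n-\sigma z\partial_zn=\Big(\int_0^z\tr n\Big)\partial_zn-An-nA-n^2,\qquad n|_{z=0}=-A .
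\]
We remove the boundary value with a fixed compactly supported function. The Dirichlet semigroup of $\partial_z^2+\sigma z\partial_z$ maps $g$ to $(e^{\tau\partial_z^2}g)(e^{\sigma t}z)$, where $g$ is extended oddly and $\tau=(e^{2\sigma t}-1)/(2\sigma)$. For $t\le1$ it is bounded on $L^1\cap L^\infty$, and its $z$-derivative has norm $O(t^{-1/2})$. The contraction principle thus gives a unique local solution with $n$ and $\sqrt t\,\partial_zn$ bounded in $L^1\cap L^\infty$. It is smooth for $t>0$, and it continues as long as $\|n\|_{L^1\cap L^\infty}$ stays bounded.

\begin{theorem}[global stability of Howarth's flow]\label{theo.sim}
Let $N_0$ be continuous on $[0,\infty)$, with $|N_0-A|\le Ce^{-\kappa_0z^2}$ and $\sym N_0+A>0$. Then the solution of \eqref{eq.N} with datum $N_0$ is global. There is $\kappa_1\in(0,\min(\kappa_0,\sigma/2))$ such that
\begin{equation}\label{e.Nbd}
|N-A|+\min(1,\sqrt t)\,|\partial_zN|\le Ce^{-\kappa_1z^2}\qquad\text{for all }t,z>0,
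\end{equation}
and for every $\kappa<\kappa_1$,
\begin{equation}\label{e.Nconv}
\lim_{t\to\infty}\ \sup_{z>0}e^{\kappa z^2}\big(|N-F|+|\partial_z(N-F)|\big)=0 .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: uniform bounds.} Write $N=S+\omega J$, where $S$ is symmetric and $J$ is the rotation by $\pi/2$. Since $SJ+JS=(\tr S)J$, we have
\begin{equation}\label{e.Sw}
\cD_hS+S^2=A^2+\omega^2I,\qquad \cD_h\omega+(\tr S)\omega=0 .
\end{equation}
For symmetric matrices, $S^2-\tilde S^2=M(S-\tilde S)+(S-\tilde S)M$ with $M=(S+\tilde S)/2$. So Lemma \ref{lem.max} is a comparison principle for the first equation.

The hypothesis and the limit at infinity give $S(0)\ge-\theta_0A$ for some $\theta_0\in(0,1)$. Put $\theta(t)=(\theta_0-c_0t)_+$ with $c_0=(1-\theta_0^2)\min a_i$. Then $-\theta(t)A$ is a subsolution. Hence $S\ge-A$ at all times, and $S\ge0$ for $t\ge t_0:=\theta_0/c_0$. The second equation now gives $|\omega|\le e^{\sigma t_0}\sup|\omega(0)|$. Consequently a large multiple of $I$ is a supersolution of the first. Thus $|N|\le C$ and $|h|\le Cz$ on the whole interval of existence.

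The difference $n=N-A$ satisfies $\cD_hn=-An-nN$. For the Euclidean norm this gives $\cD_h|n|^2\le C|n|^2$. Comparison with a multiple of $\exp(Kt-\kappa_0e^{-Kt}z^2)$, for large $K$, yields a Gaussian bound on every finite time interval. The solution is therefore global.

\smallskip
\emph{Step 2: uniform decay in $z$.} For $t\ge t_0$ we have $h\ge0$. So $\epsilon(1-e^{t_0-t})(1-e^{-z})I$ is a subsolution as soon as $2\epsilon+\epsilon^2\le\min a_i^2$. Hence there is $c>0$ such that
\begin{equation}\label{e.low}
S\ge c\zeta I\quad\text{for }t\ge t_0+1,\qquad h\ge cz\quad\text{for }t\ge t_0+1,\ z\ge1 .
\end{equation}
Since $S\ge0$, we have $\tr(n^T(An+nN))\ge0$, and so $\cD_h|n|^2\le0$. On the other hand, $\cD_he^{-\kappa z^2}\ge0$ for $z\ge1$ and $\kappa\le c/2$. Comparison gives a Gaussian bound on $n$ that is uniform in time.

We now apply Lemma \ref{lem.grad} with $\ell=\min(\sqrt t,\zz^{-1})$, to $N$ for $z\le2$ and to $n$ for $z\ge2$. After decreasing the Gaussian exponent we obtain \eqref{e.Nbd}. In particular $|h-\sigma z|\le C$.

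\smallskip
\emph{Step 3: convergence.} By \eqref{e.low} and Lemma \ref{lem.max}(ii), $\omega\to0$ uniformly. By parabolic regularity, every sequence $t_j\to\infty$ has a subsequence along which $N(t_j+\cdot)$ and its $z$-derivative converge locally uniformly, up to the wall. The limit is a symmetric solution $S$ of \eqref{eq.N} defined for all $t\in\R$. It satisfies $S\ge c\zeta I$, $h\ge0$ and $|h-\sigma z|\le C$. In view of \eqref{e.Nbd}, it suffices to show that $S=F$.

For large $s$ we have
\begin{equation}\label{e.up}
h(t,z)\le H(z+s)\qquad\text{for all }t\in\R,\ z\ge0 .
\end{equation}
Let $s\ge0$ be the least number with this property. Put $Z=F(z+s)-S$ and $M=(F(z+s)+S)/2$. Then
\[
\cD_hZ+MZ+ZM=\big(H(z+s)-h\big)F'(z+s)\ge0 .
\]
Lemma \ref{lem.max}(ii), with the initial time tending to $-\infty$, gives $S\le F(z+s)$. We take the trace and integrate. Since $H'\le\sigma$,
\[
h\le H(z+s)-H(s)\le H\big(z+s-H(s)/\sigma\big).
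\]
By minimality $H(s)=0$. Thus $s=0$ and $S\le F$.

Similarly, let $s\ge0$ be the least number such that $h\ge H((z-s)_+)$ everywhere. The same comparison on $z>s$ gives $S\ge F(z-s)$ there. Suppose $s>0$. Using $S\ge c\zeta I$ on $(0,s/2)$, we find
\[
h\ge H((z-s)_+)+\mu\quad\text{for }z\ge s/2,\qquad \mu=2c\int_0^{s/2}\zeta\,dz>0 .
\]
Then $s$ can be lowered by $\min(s/2,\mu/\sigma)$, which contradicts its minimality. So $s=0$ and $S\ge F$.
\end{proof}

\subsection{Local stability with respect to analytic perturbations}

Put $V=U-Ax$ and $\chi=F_1/a_1$. We say that $({\rm H}_{R,\varepsilon})$ holds if $V,\Gamma,\gamma$ are holomorphic in $\DD_R$ and $|V|+|\Gamma|+|\gamma|\le\varepsilon\le1$ there.

Given a bounded solution $N$ of \eqref{eq.N}, we look for a solution of \eqref{eq.P} in the form $u=u^a+v$, with $u^a=Nx+\chi V$. The equation for $v$ is
\begin{equation}\label{eq.v}
\partial_tv+\cL_Nv=\cR-\cN(v),\qquad v|_{z=0}=0,
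\end{equation}
where
\begin{align*}
\cN(v)&=B_0(\chi V,v)+B_0(v,\chi V)+B_1(u^a,v)+B_1(v,u^a)+B(v,v),\\
\cR&=U\cdot\nabla U+\Gamma(U,U)-A^2x+\chi''V-B(u^a,u^a)+B_0(Nx,Nx).
\end{align*}
When $\cR$ is expanded, the terms free of $V,\Gamma,\gamma$ cancel. The remaining terms without a $z$-derivative cancel when $N=A$ and $\chi=1$. Hence, under $({\rm H}_{R,\varepsilon})$, we have on $\DD_{R-1}$
\begin{equation}\label{e.res}
|\cR|\le C_R\,\varepsilon\zz\big(|N-A|+|\partial_zN|+1-\chi+|\chi'|+|\chi''|\big).
\end{equation}

\begin{proposition}[local stability]\label{prop.loc}
Let $\kappa\in(0,\sigma/2)$ and $N=F$. There is $\delta_0>0$ such that, under $({\rm H}_{3,\delta_0})$, the equation \eqref{eq.v} has a steady solution $v^s\in X$ with the following property. Every datum with $\|v_0\|_X\le\delta_0$ gives a global solution $v$, and
\[
\|v(t)-v^s\|_X\le Ce^{-\lambda_0t}.
\]
\end{proposition}

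\begin{proof}
Set $|v|_*=[v/\zeta]+[\nabla v/\zeta]+[\zz\partial_zv/\rho]$. The definitions of the norms give
\[
|e^{\lambda t}v|_*+[e^{\lambda t}v/(\zeta\rho)]+[e^{\lambda t}\nabla v/(\zeta\rho)]\le C\|v\|_{X_\lambda},
\qquad
\|f\|_{Y_\lambda}\le[e^{\lambda t}f/(\zeta^2\rho)] .
\]
Moreover $\int_0^z\zeta\le\zeta^2\zz$, and the norm $[\,\cdot\,]$ is submultiplicative. Therefore
\begin{equation}\label{e.bil}
\|B_0(v,\tilde v)\|_{Y_\lambda}+\|B_0(\tilde v,v)\|_{Y_\lambda}\le C|\tilde v|_*\|v\|_{X_\lambda}.
\end{equation}
The same bound holds for $B_1$, with the additional factor $[\Gamma]+[\gamma]$.

By Lemma \ref{lem.F}, \eqref{e.res} and Cauchy's inequalities,
\[
|\chi V|_*+[\Gamma]+[\gamma]+\|\cR\|_{Y_0}\le C\delta_0,\qquad |u^a|_*\le C .
\]
For $0\le\lambda\le\lambda_0$ it follows that
\begin{equation}\label{e.lip}
\|\cN(v)-\cN(\tilde v)\|_{Y_\lambda}\le C\big(\delta_0+\|v\|_{X_0}+\|\tilde v\|_{X_0}\big)\|v-\tilde v\|_{X_\lambda}.
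\end{equation}
If $\delta_0$ is small, Proposition \ref{prop.lin} with $\lambda=0$ and the contraction principle give a global solution in a ball of radius $C\delta_0$ in $X_0$.

Let $v$ and $\tilde v$ be two solutions in this ball. We apply \eqref{e.lin} and \eqref{e.lip} with $\lambda=\lambda_0$ on a finite time interval, where all the norms are finite. Absorbing the small term and letting the interval grow, we obtain
\[
\|v(t)-\tilde v(t)\|_X\le Ce^{-\lambda_0t}\|v(0)-\tilde v(0)\|_X .
\]
The choice $\tilde v=v(\cdot+s)$, with $s>0$ arbitrary, shows that $v(t)$ converges in $X$ at the stated rate. The limit $v^s$ is a steady solution. By the same inequality it does not depend on $v_0$.
\end{proof}

\subsection{Existence on a prescribed time interval}

Let $N$ and $\kappa_1$ be as in Theorem \ref{theo.sim}, and let $0<\kappa\le\kappa_1/4$. On a bounded time interval we can afford to let the radius of analyticity decrease.

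\begin{proposition}\label{prop.fin}
For every $T\ge1$ there are $R\ge3$ and $\varepsilon_T,C_T>0$ with the following property. If $\varepsilon\le\varepsilon_T$, if $({\rm H}_{R,\varepsilon})$ holds, and if
\begin{equation}\label{e.close}
\|u_0-U-(N_0-A)x\|_{R,\kappa_1}\le\varepsilon,
\end{equation}
then \eqref{eq.P} has a solution $u=Nx+\chi V+v$ on $(0,T]\times\DD_2\times(0,\infty)$, and
\[
\sup_{0<t\le T}\big(\|v(t)\|_{2,\kappa}+\sqrt t\,\|\partial_zv(t)\|_{2,\kappa}\big)+\|v(T)\|_X\le C_T\varepsilon .
\]
\end{proposition}

\begin{proof}
Constants may depend on $T$. For a parameter $\Lambda\ge1$ define
\[
r(t)=2e^{\Lambda(\sqrt T-\sqrt t)},\qquad \rho_t=e^{-\kappa(2-\sqrt{t/T})z^2},\qquad \Phi_m=\frac{r(t)^{-m}\rho_t}{m+z^2}.
\]
We work with the following norms, where the suprema are over $0<t\le T$ and $z>0$:
\begin{align*}
\|v\|_{X^T}&=\sum_\beta\sup\frac{r(t)^m}{\rho_t}\Big((m+z^2)|v_\beta|+\sqrt t\,\zz|\partial_zv_\beta|\Big),\\
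\|f\|_{Y^T}&=\sum_\beta\sup\frac{r(t)^m}{\rho_t}\sqrt t\,|f_\beta| .
\end{align*}

\emph{The linear problem.} Since $|h-\sigma z|\le C$ and $4\kappa<\sigma$, the computation \eqref{e.phi} gives $-\partial_z^2\Phi_m-h\partial_z\Phi_m\ge-C\Phi_m$. Adding the time derivative, we find for large $\Lambda$
\begin{equation}\label{e.Phi}
\cD_h\Phi_m\ge\frac{\Lambda m+\kappa T^{-1/2}z^2}{4\sqrt t}\,\Phi_m .
\end{equation}
Write $\partial_t+\cL_N=\cD_h+\cK$, where
\[
\cK v=Nx\cdot\nabla v+Nv-\Big(\int_0^z\nabla\cdot v\Big)(\partial_zN)x .
\]
The operator $\cK$ preserves the degree in $x$. It sends each monomial to a bounded number of monomials, with factors of size $O(m)$. By \eqref{e.Nbd},
\[
|\partial_zN|\,m\int_0^z\Phi_m\,dz'\le Ct^{-1/2}e^{-\kappa_1z^2}r(t)^{-m}\le Ct^{-1/2}m\Phi_m .
\]
With $\|v\|_\Phi=\sum_\beta\sup|v_\beta|/\Phi_m$, we conclude that
\begin{equation}\label{e.K}
\sum_\beta\sup\frac{\sqrt t\,|(\cK v)_\beta|}{m\Phi_m}\le C_1\|v\|_\Phi,
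\end{equation}
where $C_1$ does not depend on $\Lambda$.

By \eqref{e.Phi}, \eqref{e.K} and the maximum principle, the solution of $\cD_h\tilde v=f-\cK v$ with $\tilde v|_{z=0}=0$ and $\tilde v|_{t=0}=v_0$ satisfies
\[
\|\tilde v\|_\Phi\le\frac{4C_1}{\Lambda}\|v\|_\Phi+C\|f\|_{Y^T}+I_0,\qquad I_0=\sum_\beta\sup_z\frac{|v_{0,\beta}(z)|}{\Phi_m(0,z)} .
\]
We now fix $\Lambda\ge8C_1$. Iteration solves $(\partial_t+\cL_N)v=f$ with these initial and boundary values, and
\[
\|v\|_\Phi+\|\cD_hv\|_{Y^T}\le C(I_0+\|f\|_{Y^T}).
\]
We apply Lemma \ref{lem.grad} to each $v_\beta$ with $\ell=\frac12\min(\sqrt t,\zz^{-1})$. The weight $r(t)^{-m}\rho_t$ increases with $t$, and
\[
\ell^{-1}\zz^{-2}+\ell\,t^{-1/2}\le Ct^{-1/2}\zz^{-1}.
\]
This gives
\begin{equation}\label{e.linT}
\|v\|_{X^T}\le C(I_0+\|f\|_{Y^T}).
\end{equation}

\emph{The nonlinear problem.} The norm $[g]_T=\sum_\beta\sup r(t)^m|g_\beta|$ is submultiplicative, because $r(t)\ge1$. Set
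\[
|v|_T=[v]_T+[\nabla v]_T+[\sqrt t\,\zz\partial_zv/\rho_t]_T .
\]
Then $|v|_T\le C\|v\|_{X^T}$, and as in \eqref{e.bil},
\[
\|B_0(v,\tilde v)\|_{Y^T}+\|B_0(\tilde v,v)\|_{Y^T}\le C|\tilde v|_T\|v\|_{X^T}.
\]
The same bound holds for $B_1$, with the additional factor $[\Gamma]_T+[\gamma]_T$.

Take $R=r(0)+2$. The datum for \eqref{eq.v} is
\[
v_0=u_0-U-(N_0-A)x+(1-\chi)V .
\]
From \eqref{e.close}, \eqref{e.res}, \eqref{e.Nbd} and Cauchy's inequalities on $\DD_{R-1}$ we get
\[
I_0+\|\cR\|_{Y^T}+|\chi V|_T+[\Gamma]_T+[\gamma]_T\le C\varepsilon,\qquad |u^a|_T\le C .
\]
For small $\varepsilon$, \eqref{e.linT} and the contraction principle give a solution of \eqref{eq.v} with $\|v\|_{X^T}\le C\varepsilon$.

The bound on $\DD_2$ follows from $r(t)\ge2$ and $\rho_t\le\rho$. At $t=T$, the factor $r(T)^m=2^m$ absorbs any power of $m$. Also $|v_\beta(T,z)|\le z\sup_{[0,1]}|\partial_zv_\beta(T)|$ for $z\le1$. Hence $\|v(T)\|_X\le C\varepsilon$.
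\end{proof}

\subsection{Proof of Theorem \ref{theo.main}}

\subsubsection*{Existence and convergence}
Let $N_0=\nabla u_0(0,\cdot)$. By \eqref{e.hyp} and Cauchy's inequalities, Theorem \ref{theo.sim} applies. We choose the constants in the following order.
\begin{itemize}
\item Fix $\kappa\le\kappa_1/4$, and take $\delta_0$ from Proposition \ref{prop.loc}.
\item By \eqref{e.Nconv}, choose $T\ge1$ such that $\|(N(T)-F)x\|_X\le\delta_0/2$.
\item Take $R,\varepsilon_T,C_T$ from Proposition \ref{prop.fin}, and choose $\varepsilon\le\min(\varepsilon_T,\delta_0)$ with $C_T\varepsilon\le\delta_0/2$.
\end{itemize}

The system \eqref{eq.P} is invariant under the dilation
\[
(u,U)(x)\mapsto r^{-1}(u,U)(rx),\qquad(\Gamma,\gamma)(x)\mapsto r\,(\Gamma,\gamma)(rx),
\]
which leaves $t$, $z$, $A$ and $N_0$ unchanged. Since $u_0(0,z)=U(0)=0$, Taylor's formula shows that after the dilation $V,\Gamma,\gamma$ and the left side of \eqref{e.close} are $O(r)$ on $\DD_R$. Replacing $u_0$ by $\tilde u_0$ adds at most $\delta/r$ to the left side of \eqref{e.close}. We choose $r$ small, and then $\delta$ small, so that $({\rm H}_{R,\varepsilon})$ and \eqref{e.close} hold for all these data.

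Proposition \ref{prop.fin} gives a solution up to time $T$, and
\[
\|u(T)-Fx-\chi V\|_X\le\delta_0 .
\]
Proposition \ref{prop.loc} continues it on $\DD_1$ for all $t\ge T$. It converges exponentially in $X$ to $u^s=Fx+\chi V+v^s$. The norm of $X$ controls $\|v\|_{1,\kappa}+\|\partial_zv\|_{1,\kappa}$. Undoing the dilation, we obtain \eqref{e.conv}.

\subsubsection*{Uniqueness}
Let $u$ be any solution with $u_0(0,z)=0$. At $x=0$, the equation \eqref{eq.P} can be read as a linear homogeneous parabolic system for $u(t,0,z)$. Its zeroth order coefficients are bounded and its drift is $O(z)$. Hence $u(t,0,z)=0$. It follows that $\nabla u(t,0,z)$ solves \eqref{eq.N}, and so it equals $N$.

Suppose that two solutions have the same Taylor coefficients of degree less than $n$, where $n\ge2$. The difference $v$ of their parts of degree $n$ solves $\cD_hv+\cK v=0$, with zero initial and boundary values. On polynomials of degree $n$ we have $\sup|\cK v|\le C_nt^{-1/2}\sup|v|$ for $t\le T$. The maximum principle and Gronwall's lemma give $v=0$. By induction and analyticity, the two solutions coincide.

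\subsubsection*{The limit}
Letting $t\to\infty$ in $u(t,0,z)=0$ and $\nabla u(t,0,z)=N(t,z)$ gives $u^s=Fx+O(|x|^2)$. Two data satisfying \eqref{e.hyp} can be treated with a common $\kappa$ and a common $r$. Proposition \ref{prop.loc} then gives the same limit for both. The proof is complete. \qed

\subsection{Optimality of the strain condition}

If the initial strain goes below $-A$ in a thick enough region, the solution can blow up. The mechanism is the one found in two dimensions by E-Engquist \cite{EE}; see also \cite{KVW,CGIM}.

\begin{proposition}\label{prop.blow}
Let the wall be flat and $U=x$. For every $\theta>1$ there is a smooth function $n_0$, with $n_0(0)=0$, $-\theta\le n_0<1$ and $1-n_0\le Ce^{-z^2}$, such that \eqref{eq.P} has no global solution with $u_0=n_0(z)x$.
\end{proposition}

\begin{proof}
Suppose that there is a global solution. By the uniqueness argument above, $\nabla u(t,0,z)=-\xi(t,z)I$, where $\xi$ is bounded on finite time intervals and
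\[
\partial_t\xi+w\partial_z\xi-\partial_z^2\xi=\xi^2-1,\qquad w=2\int_0^z\xi\,dz' .
\]
The strong maximum principle gives $\xi>-1$. Put
\[
\mu_0=\frac{\theta-1}2,\qquad \mu(t)=\frac1{\mu_0^{-1}-t},\qquad b=\frac{\mu_0}2,\qquad \ell(t)=\Big(\frac{\mu+2}{b}\Big)^{1/2}.
\]
Let $z_c'=w(t,z_c)$ with $z_c(0)=\ell(0)+1$. With $y=z-z_c(t)$, define
\[
\underline\xi=1+\mu-by^2\qquad\text{for }|y|\le\ell .
\]
Since $\underline\xi(0)\le1+\mu_0<\theta$, we can choose $n_0$ as in the statement with $-n_0>\underline\xi(0)$ for $|y|\le\ell(0)$.

As long as $z_c>\ell$, and $\xi\ge\underline\xi$ for $|y|\le\ell$, we have
\[
z_c'\ge-2z_c+\tfrac43(\mu+2)\ell,\qquad \ell'\le\tfrac12\mu\ell .
\]
Hence $(z_c-\ell)'\ge-2(z_c-\ell)$, and the interval $|y|\le\ell$ stays away from the wall.

Consider a first point of contact between $\xi$ and $\underline\xi$. It is not at $|y|=\ell$, where $\underline\xi=-1$. At an interior contact point put $Y=by^2\le\mu+2$. Then
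\begin{align*}
(1+\mu-Y)^2-1&\le\partial_t\underline\xi+w\partial_z\underline\xi-\partial_z^2\underline\xi
=\mu^2+2b-4by\int_{z_c}^{z_c+y}\xi\,dz'\\
&\le\mu^2+2b-4Y\big(1+\mu-\tfrac13Y\big).
\end{align*}
This reads $2(\mu-b)+Y\big(2+2\mu-\frac13Y\big)\le0$, which is false. So there is no contact, and $\xi(t,z_c(t))>1+\mu(t)\to\infty$ as $t\uparrow\mu_0^{-1}$. This contradicts the boundedness of $\xi$.
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{AWXY} R.~Alexandre, Y.-G.~Wang, C.-J.~Xu and T.~Yang. Well-posedness of the Prandtl equation in Sobolev spaces. {\em J. Amer. Math. Soc.}, 28:745--784, 2015.

\bibitem{BD} K.~Brattkus and S.~H.~Davis. The linear stability of plane stagnation-point flow against general disturbances. {\em Quart. J. Mech. Appl. Math.}, 44:135--146, 1991.

\bibitem{CGIM} C.~Collot, T.-E.~Ghoul, S.~Ibrahim and N.~Masmoudi. On singularity formation for the two-dimensional unsteady Prandtl system around the axis. {\em J. Eur. Math. Soc.}, 24:3703--3800, 2022.

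\bibitem{EE} W.~E and B.~Engquist. Blowup of solutions of the unsteady Prandtl's equation. {\em Comm. Pure Appl. Math.}, 50:1287--1293, 1997.

\bibitem{GaMa} Th.~Gallay and Y.~Maekawa. Three-dimensional stability of Burgers vortices. {\em Comm. Math. Phys.}, 302:477--511, 2011.

\bibitem{GWZ} Y.~Guo, Y.~Wang and Z.~Zhang. Dynamic stability for steady Prandtl solutions. arXiv:2208.00569.

\bibitem{Ha} R.~S.~Hamilton. Four-manifolds with positive curvature operator. {\em J. Differential Geom.}, 24:153--179, 1986.

\bibitem{Hs} S.~P.~Hastings. An existence theorem for a problem from boundary layer theory. {\em Arch. Rational Mech. Anal.}, 33:103--109, 1969.

\bibitem{Ho} L.~Howarth. The boundary layer in three dimensional flow. II. The flow near a stagnation point. {\em Philos. Mag. (7)}, 42:1433--1440, 1951.

\bibitem{IV} M.~Ignatova and V.~Vicol. Almost global existence for the Prandtl boundary layer equations. {\em Arch. Ration. Mech. Anal.}, 220:809--848, 2016.

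\bibitem{JLY} H.~Jia, Z.~Lei and C.~Yuan. Global well-posedness and regularity of the dynamical Prandtl equation. arXiv:2606.13134.

\bibitem{KVW} I.~Kukavica, V.~Vicol and F.~Wang. The van Dommelen and Shen singularity in the Prandtl equations. {\em Adv. Math.}, 307:288--311, 2017.

\bibitem{LMY} W.-X.~Li, N.~Masmoudi and T.~Yang. Well-posedness in Gevrey function space for 3D Prandtl equations without structural assumption. {\em Comm. Pure Appl. Math.}, 75:1755--1797, 2022.

\bibitem{Li} G.~M.~Lieberman. {\em Second order parabolic differential equations}. World Scientific, 1996.

\bibitem{LWY1} C.-J.~Liu, Y.-G.~Wang and T.~Yang. On the ill-posedness of the Prandtl equations in three-dimensional space. {\em Arch. Ration. Mech. Anal.}, 220:83--108, 2016.

\bibitem{LWY2} C.-J.~Liu, Y.-G.~Wang and T.~Yang. Global existence of weak solutions to the three-dimensional Prandtl equations with a special structure. arXiv:1509.03856.

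\bibitem{MMP} Y.~Maekawa, H.~Miura and C.~Prange. On stability of blow-up solutions of the Burgers vortex type for the Navier-Stokes equations with a linear strain. {\em J. Math. Fluid Mech.}, 21, 2019.

\bibitem{MW} N.~Masmoudi and T.~K.~Wong. Local-in-time existence and uniqueness of solutions to the Prandtl equations by energy methods. {\em Comm. Pure Appl. Math.}, 68:1683--1741, 2015.

\bibitem{OS} O.~A.~Oleinik and V.~N.~Samokhin. {\em Mathematical models in boundary layer theory}. Chapman \& Hall/CRC, 1999.

\bibitem{PZ} M.~Paicu and P.~Zhang. Global existence and the decay of solutions to the Prandtl system with small analytic data. {\em Arch. Ration. Mech. Anal.}, 241:403--446, 2021.

\bibitem{PX1} X.~Pan and C.-J.~Xu. Global tangentially analytical solutions of the 3D axially symmetric Prandtl equations. arXiv:2202.05969.

\bibitem{PX2} X.~Pan and C.-J.~Xu. Long-time existence of Gevrey-2 solutions to the 3D Prandtl boundary layer equations. arXiv:2212.02113.

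\bibitem{PRST} G.~Ponce, R.~Racke, T.~C.~Sideris and E.~S.~Titi. Global stability of large solutions to the 3D Navier-Stokes equations. {\em Comm. Math. Phys.}, 159:329--341, 1994.

\bibitem{SC} M.~Sammartino and R.~E.~Caflisch. Zero viscosity limit for analytic solutions of the Navier-Stokes equation on a half-space. I. {\em Comm. Math. Phys.}, 192:433--461, 1998.

\bibitem{XZ} Z.~Xin and L.~Zhang. On the global existence of solutions to the Prandtl's system. {\em Adv. Math.}, 181:88--133, 2004.

\end{thebibliography}

\end{document}
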